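\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sD}{\mathsf{D}}

\newtheorem*{Theorem A}{Theorem A}
\newtheorem*{Theorem B}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
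\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Sharp Bound for Total Scalar Curvature]{The Sharp Bound for Total Scalar Curvature in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-dimensional Riemannian manifold with sectional curvature $\ge 1$. We prove that if $n$ exceeds a universal constant, then the total scalar curvature of $M$ is at most that of the unit sphere, with equality only for the unit sphere. No assumption is made on the volume, the topology or the curvature operator. This confirms a conjecture of N.~Li for manifolds of all sufficiently large dimensions, as well as for their non-collapsed limits and for manifolds with convex boundary. The main step is a Gaussian form of Petrunin's curvature integral estimate whose constant is sublinear in the dimension.
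\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two problems motivate this paper. Both concern the constant in the following theorem.

\begin{theorem}[Petrunin \cite{Pet09}]\label{t:Pet}
If $M$ is a complete $n$-manifold with $\sec_M\ge -1$, then $\int_{B_1(p)}\scal\le C(n)$ for every $p\in M$.
\end{theorem}

Li \cite{Li26} extended this estimate to a class of Alexandrov spaces with boundary and singularities. The first problem is his conjecture on its sharp form in positive curvature.

\begin{conjecture}[Conjecture 1.14 in \cite{Li26}]\label{c:Li}
Let $Y$ be an Alexandrov space of dimension $n\ge3$ with curvature $\ge1$, and let $Y_1$ be its smooth part. Then $\int_{Y_1}\scal\le n(n-1)\vol(\dS^n)$, with equality only for the unit sphere $\dS^n$. If $\partial Y\ne\varnothing$, then the bound can be halved, with equality only for the hemisphere.
\end{conjecture}

Ge, Li and Li \cite{GLL26}, and independently Xu \cite{Xu26b}, proved the inequality for closed manifolds whose \emph{curvature operator} is at least the identity. This covers smooth $3$-manifolds. Their proofs discard the higher terms of the Chern--Gauss--Bonnet formula, which in high dimensions have no sign under a sectional curvature bound. Under $\sec\ge1$, Jiang and Li \cite{JL26} bounded $\int(\scal-n(n-1))$ by an unspecified $C(n)$ times the volume deficit. Our main result is the following.

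\begin{Theorem A}
There are universal constants $n_0$ and $c>0$ with the following property. If $M$ is a closed Riemannian manifold of dimension $n\ge n_0$ with $\sec_M\ge1$, then
\begin{align}\label{e:A}
\int_M\big(\scal-n(n-1)\big)\le e^{-(\log n)^c}\,n(n-1)\big(\vol(\dS^n)-\vol(M)\big).
\end{align}
In particular,
$$\int_M\scal\le n(n-1)\vol(\dS^n),$$
and equality holds if and only if $M$ is isometric to $\dS^n$.
\end{Theorem A}

\begin{remark}
The manifold may be arbitrarily collapsed. A lower Ricci bound would not suffice, by Xu's examples \cite{Xu26a}; see the introduction of \cite{GLL26}.
\end{remark}

\begin{corollary}\label{c:Alex}
Let $n\ge n_0$. Conjecture \ref{c:Li} holds for non-collapsed limits of closed $n$-manifolds $M_i$ with $\sec_{M_i}\ge1-o(1)$. It also holds for smooth compact $n$-manifolds with $\sec\ge1$ and convex boundary.
\end{corollary}

The second problem is to find the size of the constant in Theorem \ref{t:Pet}; see Question 1.13 in \cite{Li26}. To compare different dimensions, we replace balls by Gaussians. For a space $X$ of dimension $N$, set
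\begin{align}\label{e:defA}
A(p,t)=\frac t2\int_X(2\pi t)^{-N/2}e^{-d(p,x)^2/2t}\,\scal(x)\,d\vol(x).
\end{align}
This quantity is scale invariant and does not change when $X$ is multiplied by a line. It resembles the Gaussian area of \cite{CM12}.

\begin{Theorem B}
Let $X$ be a complete manifold with $\sec\ge0$, or the Euclidean cone over a closed manifold with $\sec\ge1$. Let $v\in[0,1]$ be its asymptotic volume ratio. If $N=\dim X\ge n_0$, then for all $p\in X$ and $T>0$,
$$\int_T^{2T}A(p,t)\,\frac{dt}t\le N e^{-(\log N)^c}(1-v).$$
\end{Theorem B}

For the cone over $M^n$, the conjectured inequality says that $A\le \frac n2(1-v)$ at the apex. Thus a polynomial bound in the dimension is not enough, and a sublinear one is.

The proofs in \cite{Pet09, Li26, JL26} use induction on the dimension of level sets and lose a factor at each step. We do not slice. Instead we use two integrations by parts. The first pairs the Einstein tensor with the Hessian comparison, as in \cite{Xu26b}. The second is a polarized Bochner formula for semiconcave functions, a tool also used in \cite{LP24}. As in the good scale coverings of \cite{LN20, Li26} and the neck analysis of \cite{JN21}, we look for a range of scales on which a monotone quantity is almost constant. Those arguments have dimensional constants, and most of our work goes into avoiding them.

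Here is the plan. Suppose that the scale average of $A$ is close to $N$ somewhere. In Section \ref{s:select} we find one point $p$ and many consecutive ranges of scales, across each of which $A(p,\cdot)$ grows by a large factor. Such growth can only come from Ricci curvature in the radial direction. Near geodesics from $p$ that continue to minimize, this curvature is bounded by the loss of volume. In Section \ref{s:neck} we build a weight from a measure on such geodesics, in two ways. The first measure is drawn from the curvature itself. It bounds the growth by roughly $N$ times a power of the volume ratio, so $X$ cannot be very collapsed at $p$. The second is drawn from the volume, and it then bounds the growth by roughly $\sqrt N$. This is a contradiction. Sections \ref{s:charts} and \ref{s:excess} supply the estimates.

We end the introduction with what is left open. We have not computed $n_0$, and our proof gives a very large value. The proof says nothing about smaller dimensions or about general Alexandrov spaces. Round spheres of radius close to $1$ show that the factor $e^{-(\log n)^c}$ in \eqref{e:A} cannot be replaced by anything below $2/n$.

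\begin{question}
Does \eqref{e:A} hold with the factor $2/n$, as it does under a curvature operator bound \cite{GLL26}? Does Theorem B hold with a constant independent of $N$?
\end{question}

\section{Gaussian Charts}\label{s:charts}

Let $X$ be as in Theorem B, and not flat. If $X$ is a cone, $o$ denotes its apex, and base points of logarithm maps are different from $o$. Otherwise all conditions involving $o$ are void. The letters $C,c$ denote universal positive constants, which may change from line to line. We always take $N$ larger than a universal constant, and we put
$$L=\log N,\qquad R=\log L,\qquad H=L^{100}.$$

\subsection{Potentials}

Let $\varphi_t(z)=(2\pi t)^{-N/2}e^{-|z|^2/2t}$ and $\gamma=\varphi_1\,dz$ on $\dR^N$. Let $\rho_t(q,x)=(2\pi t)^{-N/2}e^{-d(q,x)^2/2t}$. For a measure $\omega$ on $X$, write $\rho_t\omega(q)=\int\rho_t(q,x)\,d\omega(x)$. Put
$$\mu=\tfrac12\scal\cdot\vol,\qquad V(q,t)=\rho_t\!\vol(q),\qquad \bA=\sup_{q,T}\int_T^{2T}A(q,t)\frac{dt}t .$$
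Thus $A(q,t)=t\rho_t\mu(q)$. The number $\bA$ is finite, by Theorem \ref{t:Pet} for manifolds and by homogeneity for cones. Since $t^{N/2}\rho_t$ increases with $t$,
\begin{align}\label{e:crude}
A(q,t)\le N\bA\qquad\text{for all }q,t.
\end{align}

The function $f_q=\frac12d(q,\cdot)^2$ satisfies $\nabla^2f_q\le g$. We identify $T_pX$ with $\dR^N$. The gradient exponential map $g_p\colon\dR^N\to X$ is $1$-Lipschitz, and it agrees with $\exp_p$ along minimizing geodesics \cite[Section 3]{Pet07}. In particular, $\log_p$ does not decrease distances. With $\hat\omega=(\log_p)_*\omega$, we get
\begin{align}\label{e:chart}
\varphi_t*\hat\omega(w)\le\rho_t\omega(g_p(w)),
\end{align}
with equality at $w=0$. By Bishop's comparison, $\widehat{\vol}=J\,dz$, where $0\le J\le1$ is radially non-increasing and vanishes from the cut locus on. Put $J_t(z)=J(\sqrt t z)$. Then $V(p,t)=\int J_t\,d\gamma$ decreases from $1$ to $v$.

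For a measure $\nu$ on $\dR^N$ and $0<b<1$, define
$$U_b\nu(z)=\int\frac{\varphi_b(\xi-\sqrt{1-b}\,z)}{\varphi_1(\xi)}\,d\nu(\xi).$$
We identify a function $F$ with the measure $F\gamma$. Then $h\mapsto U_{1-e^{-h}}$ is the Ornstein--Uhlenbeck semigroup. It is symmetric in $L^2(\gamma)$, with eigenvalues $e^{-kh}$, $k=0,\frac12,1,\dots$. Let $m_t=m_{p,t}$ be the image of $t\rho_t(p,\cdot)\mu$ under
$$x\mapsto\xi=\log_p(x)/\sqrt t .$$
Its mass is $|m_t|=A(p,t)$, and \eqref{e:chart} gives
\begin{align}\label{e:frost}
b\,U_bm_t(z)\le A\big(g_p(\sqrt{(1-b)t}\,z),\,bt\big).
\end{align}

We use two standard facts about a $1$-Lipschitz function $\psi$ on $\dR^N$ \cite{Led01}. The first is the concentration inequality $\int e^{s(\psi-\int\psi d\gamma)}d\gamma\le e^{s^2/2}$. The second follows from Gaussian isoperimetry: if $\gamma\{\psi>a\}\le\delta\le\frac12$, then $\gamma\{\psi>a+x\}\le\delta e^{-x^2/2}$ for $x\ge0$.

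\begin{lemma}\label{l:gauss}
Let $h=\int_{b_0}^{b_1}\varphi_b*\nu\,db$ for a measure $\nu$, and suppose that $0<h\le1$.
\begin{enumerate}[label=(\roman*)]
\item The function $\sqrt{-\log h}$ is $(2b_0)^{-1/2}$-Lipschitz.
\item If $s\le4b_0$ and $\int h(\sqrt sz)\,d\gamma\ge e^{-P}$ with $P\ge1$, then $\int h(\sqrt sz)^{-1/20}d\gamma\le e^{CP}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $F=-\log h$ is nonnegative and $\nabla^2F\le1/b_0$. Hence $|\nabla F|^2\le2F/b_0$, which is (i). This is the Euclidean case of Hamilton's gradient estimate. The function $\psi(z)=\sqrt{F(\sqrt sz)}$ is $\sqrt2$-Lipschitz, and $\gamma\{\psi^2\le P+1\}\ge e^{-P}/2$. Concentration gives first $\int\psi\,d\gamma\le C\sqrt P$ and then (ii).
\end{proof}

\subsection{Integration by parts}

Fix $p$. Write $f=f_p$ and $\rho=\rho_t(p,\cdot)$, and set
$$\sD=2t\partial_t+\nabla f\cdot\nabla,\qquad \fb=(N-\Delta f)\vol,\qquad \sn=\sqrt N+\big||\xi|^2-N\big|.$$
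Here $\fb$ is a nonnegative measure, which includes a part on the cut locus. Note that $|\xi|\le\sn$ and $\|\sn\|_{L^8(\gamma)}\le C\sqrt N$.

All integrands below have Gaussian decay, so there are no boundary terms at infinity. A cutoff at distance $\epsilon$ from $o$ produces an error $O(\epsilon^{N-3})$, so there are none at the apex either.

\begin{lemma}\label{l:vol}
Let $F(x,t)\ge0$ be continuous, and suppose that $F(x,t)\le\hat F(\xi)$ whenever $\sqrt t\,\xi$ is a logarithm of $x$. Then
$$\int_{t_-}^{t_+}\frac{dt}t\int F\rho\,d\fb\le2\int\hat F\,(J_{t_-}-J_{t_+})\,d\gamma .$$
\end{lemma}

\begin{proof}
For a test function $\phi$, we have $\int\phi\,d\fb=\int(N\phi+\nabla f\cdot\nabla\phi)$. In polar coordinates this equals $\int_{\dS^{N-1}}\int\phi\,r^N(-dJ)$. Take $\phi=F\rho$, and for fixed $r$ substitute $|\xi|=r/\sqrt t$.
\end{proof}

\begin{lemma}\label{l:mono}
Let $\Theta(x,t)\ge0$ be bounded and locally Lipschitz, with derivatives of polynomial growth. Then $W(t)=t\int\rho\,\Theta\,d\mu$ satisfies
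$$2tW'\le t\int\rho\,\sD\Theta\,d\mu-t\int\Ric\big(\nabla f,\nabla(\rho\Theta)\big).$$
\end{lemma}

\begin{proof}
The tensor $G=\frac12\scal\cdot g-\Ric$ is divergence free and has trace $\frac{N-2}2\scal$. It is nonnegative because $\sec\ge0$. Therefore
$$t\int G\big(\nabla f,\nabla(\rho\Theta)\big)=-t\int\rho\Theta\,\langle G,\nabla^2f\rangle\ge-(N-2)W .$$
Since $\sD\rho=-N\rho$, we also have
$$2tW'=-(N-2)W+t\int\rho\,\sD\Theta\,d\mu-t\int\nabla f\cdot\nabla(\rho\Theta)\,d\mu .$$
Combining the two gives the lemma.
\end{proof}

By a \emph{kernel} we mean a family of functions
$$K(x)=\mathrm{const}\cdot\exp\big(-(\alpha f(x)+\kappa f_q(x))/t\big),\qquad\alpha,\kappa>0,$$
indexed by a measure space. The positive constant, $\alpha$, $\kappa$ and $q$ may all depend on the index. Write $[F]$ for the integral of $FK$ over the index. Put $u=[1]$ and $\beta=\sqrt{\alpha+\kappa}$, and define $Z\in T_xX$ by $\beta Z=\sqrt t\,\nabla\log K$. Finally, let
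$$\Lambda(x)=\sup_{|\be|=1}\Big[1+|\langle Z,\be\rangle|+N^{-1/2}\big(N-|Z|^2+\langle Z,\be\rangle^2\big)_+\Big].$$
By Jensen's inequality, if for every unit vector $\be$
\begin{align}\label{e:expmom}
\big[e^{c\langle Z,\be\rangle^2}\big]+\big[e^{c(N-|Z|^2)/\sqrt N}\big]\le\Sigma,
\end{align}
then $\Lambda+[\langle Z,\be\rangle^2]\le Cu\log(2\Sigma/u)$.

\begin{lemma}\label{l:kernel}
Suppose that $\beta\le\beta_0$, where $\beta_0\ge1$. Let $\psi\ge0$ be locally Lipschitz, and let $F$ be continuous of polynomial growth, with
$$\sn\psi\Lambda+\sqrt t\,|\nabla\psi|\,(\Lambda+u\sn)\le F\quad\text{almost everywhere}.$$
Then
$$\int\rho\psi\,\Ric\big(\nabla f,\,[\alpha]\nabla f+t\nabla u\big)\le C\beta_0^3\int F\rho\,d\fb .$$
\end{lemma}

\begin{proof}
Put $\bx=\nabla f/\sqrt t$ and
$$Y=\rho\psi\big([\alpha]\nabla f+t\nabla u\big)=-\rho\psi[\kappa\nabla f_q]=\sqrt t\,\rho\psi[\alpha\bx+\beta Z].$$
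Since $\nabla^2f_q\le g$, we have $-\nabla Y\le\rho\mathsf M$ as quadratic forms, in the sense of distributions, where
$$\mathsf M=\psi\big[\kappa g-(\beta Z-\bx)\otimes(\beta Z+\alpha\bx)\big]-\sqrt t\,\nabla\psi\otimes[\beta Z+\alpha\bx].$$
Let $\be$ be a unit vector and $\bx^\perp=\bx-\langle\bx,\be\rangle\be$. Using $\kappa=\beta^2-\alpha$, we find
\begin{align*}
\tr\mathsf M-\mathsf M(\be,\be)\le{}&\psi\big[\alpha(|\bx|^2-N)+\beta^2(N-|Z|^2+\langle Z,\be\rangle^2)+(1-\alpha)\beta\langle Z,\bx^\perp\rangle\big]\\
&+2\sqrt t\,|\nabla\psi|\,\big|[\beta Z+\alpha\bx]\big|\ \le\ C\beta_0^3F .
\end{align*}

Suppose first that $f$ is smooth. Then $B=g-\nabla^2f$ and $\mathsf T=(\tr B)g-B$ are nonnegative, and $\operatorname{div}\mathsf T=\Ric(\nabla f)$. Diagonalizing $B$, we get
$$\int\Ric(\nabla f,Y)=-\int\langle\mathsf T,\nabla Y\rangle\le\int\rho\langle\mathsf T,\mathsf M\rangle\le C\beta_0^3\int F\rho\,\tr B .$$
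In general, cut $Y$ off to have compact support and keep it fixed. By \cite{GW79}, on this support $f$ is a uniform limit of smooth functions $f^\epsilon$ with $\nabla^2f^\epsilon\le(1+\epsilon)g$. Apply the argument to $B=(1+\epsilon)g-\nabla^2f^\epsilon$. The measures $\tr B\cdot\vol$ converge weakly to $\fb$, and $F$ is continuous.
\end{proof}

\subsection{Stable functions}

We will move the base point many times. The next notion records properties that survive a typical move at a smaller scale.

Call a measure $\nu$ on $\dR^N$ \emph{tame} if $\|U_{1/2}\nu\|_{L^2(\gamma)}\le N^{10}$. For example, $\gamma$ is tame. By \eqref{e:frost}, so is $m_{q,t}/\lambda$ if $A\le N^2\lambda$ everywhere.

\begin{definition}
A continuous function $\Psi\colon X\to[0,\infty)$ is $T$-stable if the following hold whenever $\Psi(p)\le20$ and $0<s\le T$.
\begin{enumerate}[label=(\roman*)]
\item $\Psi\le\Psi(p)+(s/T)^{1/4}$ on $B_{\sqrt s}(p)$.
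\item For every tame $\nu$,
$$\nu\big\{z\colon\Psi(g_p(\sqrt sz))>\Psi(p)+(s/T)^{1/4}\big\}\le N^{-100}s/T .$$
\end{enumerate}
It is strongly $T$-stable if (ii) holds with an additional factor $\frac12$.
\end{definition}

The maximum of two strongly $T$-stable functions is $T$-stable. Suppose that $\Psi$ is $T$-stable, $\Psi(q)\le1$ and $T'\le10^{-8}T$. Then the \emph{zoom of $\Psi$ at $(q,T')$}, defined as
$$(T/T')^{1/4}\big(\Psi-\Psi(q)\big)_+,$$
is strongly $T'$-stable. Wherever the zoom is at most $20$, we have $\Psi\le2$.

\begin{lemma}\label{l:stable}\quad
\begin{enumerate}[label=(\alph*)]
\item The function $d(q,\cdot)/(10\sqrt{NT})$ is strongly $T$-stable.
\item If $\rho_b\omega\le N^5$ on $X$ for $b\in[T/2,2T]$, then
$$\Psi_{\omega,T}(q)=\min_{0\le s\le T/8}\Big(\frac{L^3s}T-\log\fint_T^{2T}\rho_{b-s}\omega(q)\,db\Big)_+$$
is strongly $(T/H)$-stable.
\end{enumerate}
\end{lemma}

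\begin{proof}
(a) The exceptional set lies in $\{|z|\ge x\}$, where $x=10\sqrt N(T/s)^{1/4}$. On this set $U_{1/2}1_{\{|z|\ge x/\sqrt2\}}\ge\frac12$. So its $\nu$-measure is at most $2N^{10}\gamma\{|z|\ge x/\sqrt2\}^{1/2}\le2N^{10}e^{-x^2/32}$.

(b) Let $T=1$ and $\Psi=\Psi_{\omega,1}$. Let $s_0$ minimize the expression in parentheses at $p$. Since $\Psi(p)\le20$, we have $s_0\le6L^{-2}$. For $0\le s\le2/H$ put
$$h_s=N^{-5}\int_1^2\varphi_{b-s_0-s}*\hat\omega\,db\le1 .$$
Then $\int h_s(\sqrt sz)\,d\gamma=h_0(0)=e^{-\psi_0^2}$ with $\psi_0^2\le6L$. By \eqref{e:chart},
$$\Psi(g_p(w))\le\Psi(p)+L^3s+\big(-\log h_s(w)-\psi_0^2\big)_+ .$$
Taking $s=0$ here and using Lemma \ref{l:gauss}(i) gives property (i).

For (ii), the function $\psi(z)=\sqrt{-\log h_{2s}(\sqrt{2s}z)}$ is $\sqrt{2s}$-Lipschitz. Let $\bar\psi$ be its mean. Concentration gives
$$e^{-\psi_0^2}\le\int e^{-\bar\psi^2-2\bar\psi(\psi-\bar\psi)}d\gamma\le e^{-(1-4s)\bar\psi^2}.$$
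Hence $\|(\psi^2-\psi_0^2)_+\|_{L^{2k}(\gamma)}\le CLk\sqrt s$ for $k\ge1$. Since $h_s(\sqrt s\,\cdot)=U_{1/2}e^{-\psi^2}$, Jensen's inequality and the symmetry of $U_{1/2}$ give, for tame $\nu$,
$$\int\big(-\log h_s(\sqrt sz)-\psi_0^2\big)_+^k\,d\nu\le N^{10}(CLk\sqrt s)^k .$$
Take $k=L+\log(1/s)$. For $s\le1/H$, both $L^3s$ and $e^{200}CLk\sqrt s$ are below $\frac12(Hs)^{1/4}$. By Markov's inequality, the exceptional set has measure at most $N^{10}e^{-200k}\le N^{-190}s$.
\end{proof}

\begin{definition}
A pair $(\lambda,T)$ is a level at $p$ if $A\le N^2\lambda$ everywhere, and there is a $T$-stable function $\Psi$ with $\Psi(p)\le2$ such that
$$A(q,s)\le\lambda\qquad\text{whenever }\Psi(q)\le10\text{ and }s\le T/2 .$$
\end{definition}

\section{The Excess Function}\label{s:excess}

In this section we measure how far a geodesic from $p$ is from being extendable. Let $R\le P\le\sqrt L$. We assume that there is a \emph{reference measure} at $p$, that is, a measure $\omega$ with
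\begin{align}\label{e:ref}
\int_{1/10}^{10}\rho_b\omega\,db\le e^{-1}\ \text{ on }X,\qquad\int_{3/4}^2\rho_b\omega(p)\,db\ge e^{-CR}.
\end{align}
The scales $a$, $t$, $T$ in this section are at most $1/100$.

\subsection{Radial Ricci curvature}

For $\vartheta>0$ define
$$E_\vartheta(x,z)=(1-\vartheta)f(z)+\vartheta f_z(x)+\vartheta(\vartheta-1)f(x).$$
In the comparison triangle with $p$ at the origin, this is $\frac12|z-\vartheta x|^2$. Since logarithm maps do not decrease distances,
\begin{align}
E_\vartheta(x,z)&\le\tfrac12|\log_pz-\vartheta\log_px|^2,\label{e:Eup}\\
E_\vartheta(x,z)&\ge\tfrac12|\log_xz-(\vartheta-1)\nabla f(x)|^2\qquad\text{if }\vartheta\ge1.\label{e:Elow}
\end{align}
Define the \emph{excess} and its Euclidean counterpart by
\begin{align*}
\cE_a(x)&=-\log\int_{1/5}^5\int(2\pi b)^{-N/2}e^{-E_\vartheta(x,z)/b}\,d\omega(z)\,db,\qquad\vartheta=\frac1{2\sqrt a},\\
\hE_\tau(\xi)&=-\log\int_{3/4-\tau}^{2-\tau}\varphi_b*\hat\omega(\sqrt\tau\,\xi)\,db,\qquad\hE=\hE_{1/4}.
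\end{align*}
By \eqref{e:Elow}, \eqref{e:ref} and \eqref{e:chart} with base point $x$, we have $\cE_a\ge1$. By \eqref{e:Eup},
\begin{align}\label{e:EhE}
\cE_a(x)\le\hE_{t/4a}(\xi)\qquad\text{if }\tfrac56t\le a\le t .
\end{align}
Lemma \ref{l:gauss} gives $\int e^{\hE_\tau/20}d\gamma\le e^{CR}$ for $\frac14\le\tau\le\frac35$. Also $e^{-\hE_\tau}=U_{1/2}e^{-\hE_{2\tau}}$, so $\hE_\tau\le U_{1/2}\hE_{2\tau}$. Hence, for every measure $\nu$,
\begin{align}\label{e:moment}
\int e^{10\hE_\tau/P}d\nu\le C\|U_{1/2}\nu\|_{L^2(\gamma)},\qquad\tfrac14\le\tau\le\tfrac3{10}.
\end{align}

\begin{lemma}\label{l:radial}
Let $\frac56t\le a\le t$. Let $\chi\ge0$ be locally Lipschitz with $\chi+\sqrt t|\nabla\chi|\le F$, where $F$ is continuous of polynomial growth. Then
$$\int\rho\chi\Ric(\nabla f,\nabla f)\le Ct\int\rho\chi\,\cE_a\,d\mu+C\int F\sn\,\cE_a^2\,\rho\,d\fb .$$
\end{lemma}

\begin{proof}
The integrand defining $u=e^{-\cE_a}$ is a kernel indexed by $(b,z)$, with
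$$\alpha=\frac{\vartheta(\vartheta-1)t}b\ge c,\qquad\beta^2=\frac{\vartheta^2t}b\le C,\qquad\sqrt b\,Z=\log_xz-(\vartheta-1)\nabla f .$$
By \eqref{e:Elow}, $K\le\varphi_b(\sqrt bZ)$. By \eqref{e:ref} and \eqref{e:chart} at $x$,
$$\iint\varphi_{(1-\epsilon)b}(\sqrt bZ-w)\,d\omega\,db\le1\qquad\text{for all }w\in T_xX,\ 0\le\epsilon\le\tfrac12 .$$
First take $\epsilon=0$ and average over $w=s\be$, with $s$ a standard normal variable. Then take $w=0$ and $\epsilon=N^{-1/2}$. These two choices give \eqref{e:expmom} with $\Sigma=C$. Thus $\Lambda\le Cu\cE_a$ and $t|\nabla\log u|^2\le C\cE_a$. Since $0\le\Ric\le\frac12\scal\cdot g$, the Cauchy--Schwarz inequality gives
$$u^{-1}\Ric\big(\nabla f,[\alpha]\nabla f+t\nabla u\big)\ge c\Ric(\nabla f,\nabla f)-Ct\,\cE_a\scal .$$
Now apply Lemma \ref{l:kernel} with $\psi=\chi/u$.
\end{proof}

\subsection{Gaussians with two centers}

In $\dR^N$, a product of two Gaussians is a Gaussian. In $X$ it may be larger by a factor exponential in $N$, because geodesics focus. The excess controls this factor. From now on,
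$$\sigma=P^{-3}.$$
Let $\theta\in\{1-4\sigma,\,1\}$. If $J_{a/\theta^2}(\zeta)>0$, put $q=\exp_p(\sqrt a\,\zeta/\theta)$ and
$$I_\theta(a,\zeta)=\int_{\sigma a}^{4\sigma a}\int(2\pi s)^{-N/2}e^{-E_\theta(q,x)/s}\,\cE_a(x)\,d\mu(x)\,ds .$$

\begin{lemma}\label{l:focus}
Let $(\lambda,T)$ be a level at $p$, and let $a\le T/10$. For every tame $\nu$ concentrated on $\{J_{a/\theta^2}>0\}$,
$$\int I_\theta(a,\zeta)\,d\nu(\zeta)\le CP\lambda\int e^{\hE/P}d\nu+N^{-30}\lambda\sqrt{a/T}.$$
\end{lemma}

\begin{proof}
Fix $\zeta$, and abbreviate $\hE=\hE(\zeta)$.

\emph{Step 1: a chart at $q$.} Put $\bar x=\log_qx-\log_qp$. For $w\in T_qX$, let $x_w=\exp_q(w-\bar q)$ and
$$\sd(w)=\tfrac12|w|^2-f(x_w).$$
In a cone we ignore the one direction that leads to $o$. The function $\sd$ is nonnegative, vanishes at $\bar q$, and is convex along rays from $\bar q$. Since $f_z(x_w)\le\frac12|w-\bar z|^2$,
\begin{align}\label{e:defect}
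E_\vartheta(x_w,z)\le\tfrac12|\bar z-\vartheta w|^2+(\vartheta-1)\sd(\bar z)-\vartheta(\vartheta-1)\sd(w)
\end{align}
for all $\vartheta>0$, with equality at $w=\bar q$.

Let $\vartheta_0=\theta/(2\sqrt a)$, so that $\vartheta_0\log_pq=\zeta/2$. By \eqref{e:Eup} and the equality case of \eqref{e:defect},
$$\int_{1/2}^{7/4}\int\varphi_b(\bar z-\vartheta_0\bar q)\,e^{-(\vartheta_0-1)\sd(\bar z)/b}\,d\omega(z)\,db\ge e^{-\hE}.$$
By \eqref{e:ref} and \eqref{e:chart}, the set $\{\vartheta_0\sd(\bar z)>8\hE\}$ contributes at most $e^{-1-2\hE}$. Remove this set from $\omega$, and let $\omega'$ be the image of the rest under $z\mapsto\bar z$. Then
\begin{align}\label{e:start}
\int_{1/2}^{7/4}\varphi_b*\omega'(\vartheta_0\bar q)\,db\ge\tfrac12e^{-\hE},\qquad h:=\int_{1/5}^5\varphi_b*\omega'\,db\le1 .
\end{align}

For $\eta\in\{3\sqrt\sigma,\,1\}$, put $w_\eta=\bar q+(w-\bar q)/\eta$ and $\vartheta_\eta=\vartheta_0/(1-(1-\theta)/\eta)$. Define
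$$\Xi(w)=\hE-\sum_\eta\log h(\vartheta_\eta w_\eta).$$
Insert \eqref{e:defect} into the definition of the excess with $\vartheta=\vartheta_\eta$. This gives
$$1\le\cE_{1/(4\vartheta_\eta^2)}(x_{w_\eta})\le C\,\Xi(w)-c\,\sd(w_\eta)/a .$$
Note that $\vartheta_1=1/(2\sqrt a)$, and that $\sd(w)\le\eta\,\sd(w_\eta)$ by convexity. The two values of $\eta$ therefore give
$$\cE_a(x)\le C\,\Xi(\bar x),\qquad\sd(\bar x)\le Ca\sqrt\sigma\,\Xi(\bar x).$$
Since $E_\theta(q,x)=\frac12|\bar x-\theta\bar q|^2-(1-\theta)\sd(\bar x)$, we conclude that
\begin{align}\label{e:IXi}
I_\theta(a,\zeta)\le C\int\Xi\,e^{C\sqrt\sigma\,\Xi}\,d\varkappa,\qquad d\varkappa(x)=\Big(\int_{\sigma a}^{4\sigma a}\varphi_s(\bar x-\theta\bar q)\,ds\Big)d\mu(x).
\end{align}

\emph{Step 2: a hitting probability.} Let $r=\sqrt{\sigma a}$. Let $w(s)$, $0\le s\le4r^2$, be a standard Brownian motion started at $\theta\bar q$. By the choice of $\vartheta_\eta$, the process $\vartheta_\eta w(s)_\eta$ is a Brownian motion started at $\vartheta_0\bar q$, in the time $\tau=\vartheta_\eta^2s/\eta^2\le\frac14$. Along it, $h$ dominates the positive martingale $\int_{1/2}^{7/4}\varphi_{b-\tau}*\omega'\,db$. By \eqref{e:start} and Lemma \ref{l:gauss}(ii), the power $-1/20$ of this martingale has mean at most $e^{C\hE}$ at time $\frac14$. Doob's inequality gives
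\begin{align}\label{e:doob}
\mathbb P\Big\{\max_s\Xi(w(s))\ge C\hE+j\Big\}\le Ce^{-cj},\qquad j\ge0 .
\end{align}

\emph{Step 3: from probability to curvature.} Let $\Omega\subset X$ be a Borel set. Suppose that $A(\cdot,s)\le\lambda'$ on the closed $2r$-neighborhood of $\Omega$ for $s\le4r^2$. Let $\mu'$ be the image of $\mu|_\Omega$ under $x\mapsto\bar x$. Let $\phi$ be the convolution of $\mu'$ with the uniform probability measure on $B_r(0)$. By Jensen's inequality, $\varphi_s*\phi\ge e^{-1/2}\varphi_s*\mu'$ for $s\ge r^2$. Hence
$$\varkappa(\Omega)\le C\,\mathbb E\int_0^{4r^2}\phi(w(s))\,ds .$$
The uniform density on $B_r(0)$ is at most $C\sqrt N\varphi_{r^2/N}$. So \eqref{e:chart} gives $\phi\le N^2\lambda'/r^2$ everywhere, and $\varphi_s*\phi\le\lambda'/s$ on the support of $\phi$. Thus $\int_0^{4r^2}\varphi_s*\phi\,ds\le CL\lambda'$ on that support. By the strong Markov property,
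$$\varkappa(\Omega)\le CL\lambda'\cdot\mathbb P\{w(\cdot)\text{ meets the support of }\phi\}.$$
By Lemma \ref{l:gauss}(i), $\sqrt\Xi$ is $(C/r)$-Lipschitz. Together with \eqref{e:doob}, this gives
\begin{align}\label{e:tail}
\varkappa(\Omega)\le CL\lambda'e^{-cj}\qquad\text{if }\Xi\ge C\hE+j\text{ on }\Omega .
\end{align}

\emph{Step 4: conclusion.} We may always take $\lambda'=N^2\lambda$. So \eqref{e:IXi} gives $I_\theta\le N^3\lambda e^{\hE/P}$ for every $\zeta$.

Let $y=\exp_p(\sqrt a\zeta)$. Then $\bar y=\theta\bar q$, so $\varphi_s(\bar x-\theta\bar q)\le\rho_s(y,x)$. Suppose that $\Psi(y)\le3$. Then $\varkappa(X)\le2\lambda$. Stability at $y$, applied to $m_{y,s}/\lambda$, gives $\varkappa\{\Psi>4\}\le2N^{-100}\lambda$. On $\{\Psi\le4\}$ we may use \eqref{e:tail} with $\lambda'=\lambda$. On $\{\Psi>4\}$ we take the geometric mean of the last bound and \eqref{e:tail} with $\lambda'=N^2\lambda$. Altogether,
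$$\varkappa\{\Xi\ge C\hE+j\}\le C\lambda\min\{1,\,Le^{-cj}\}.$$
Now \eqref{e:IXi} gives
$$I_\theta\le C\lambda(\hE+R)e^{C\sqrt\sigma(\hE+R)}\le CP\lambda e^{\hE/P}.$$
The set of $\zeta$ with $\Psi(y)>3$ has $\nu$-measure at most $N^{-100}a/T$. On this set we use the first bound, the Cauchy--Schwarz inequality and \eqref{e:moment}.
\end{proof}

\section{Selection of Scales}\label{s:select}

In high dimensions a Gaussian is concentrated on a thin shell. So a large value of $A$ does not immediately give a center at which $A$ is large on two distant scales. We first produce such a center, and then iterate.

\subsection{Two scales at one center}

Fix $p$ and $\lambda>0$. Let $0\le\chi\le1$ be supported in an interval of length at most $1$. Put
\begin{align*}
F_h(r,z)&=\lambda^{-1}\chi(r)\,U_{1-e^{-h}}m_{e^r}(z),\\
\Gamma(h,l)&=\iint F_h(r,z)\,F_{h+l}(r+l,z)\,d\gamma(z)\,dr .
\end{align*}
By \eqref{e:frost}, the two factors in $\Gamma$ are lower bounds for potentials at the same point
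$$q(r,z)=g_p(e^{(r-h)/2}z).$$

\begin{lemma}\label{l:two}
Let $0<\iota\le\frac12$ and $0<h_0\le\frac14$. Assume that
\begin{enumerate}[label=(\alph*)]
\item $\iota\le\iint F_h\le C$;
\item $\int_{D-h}^{2D-h}\Gamma(h,l)\,dl\le C$ whenever $h\le\frac14$ and $h\le D$;
\item $\iint F_h^2\le C/h$ for $h\le h_0$.
\end{enumerate}
Put $\eta=c\iota^2/(\log(1/h_0)+\iota^{-24})$, and suppose that $\eta\ge L^{-2}$. Then there are $h\le\frac14$ and $D$ such that
\begin{align}\label{e:two}
\int_{D-h}^{2D-h}\Gamma(h,l)\,dl\ge\eta,\qquad\eta^2\le H^{5/2}h/D\le\eta^{-2}.
\end{align}
Moreover, there are $q=q(r,z)$ and scales $s,S$ with $\chi(r)>0$, $H^2s\le S\le CDe^r$ and
\begin{align}\label{e:pair}
\int_S^{2S}A(q,t)\frac{dt}t\ge c\eta\lambda,\qquad A(q,s)>H^{-3}\lambda .
\end{align}
Here $(r,z)$ can be chosen outside any set that contributes at most $\eta/2$ to \eqref{e:two}.
\end{lemma}

\begin{proof}
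Expand in Hermite polynomials in $z$, and take the Fourier transform in $r$. This gives a positive measure $\fs$ on the complex numbers $w=k+i\tau$, $k\ge0$, with $\Gamma(h,l)=\operatorname{Re}\int e^{-2kh-wl}d\fs$. Put
$$\cN(h,T)=\int_0^\infty e^{-l/T}\Gamma(h,l)\,dl=\int e^{-2kh}\operatorname{Re}\frac1{w+1/T}\,d\fs .$$
By (b), $\cN(h,h)\le C$. Therefore
\begin{align}\label{e:spec}
\fs\{|w|\le x\}\le Cx\qquad\text{for }x\ge1 .
\end{align}
The part $k=0$ and (a) give $\cN(h,1)\ge c\iota^2$.

For $T\le1$, let $\cG(h,T)=\cN(h,2T)-\cN(h,T)$. Its spectral integrand is $e^{-2kh}$ times a function of size at most $CT(1+T|w|)^{-2}$. By \eqref{e:spec}, it extends to $h=0$, and
\begin{align}\label{e:cont}
|\cG(h,T)-\cG(0,T)|\le C\sqrt{h/T}.
\end{align}

Let $Q$ be a power of $2$ comparable to a large multiple of $\iota^{-4}$. For $h\le h_0Q^{-2}$, (c) gives $\cN(h,Qh)\le CQ$. More precisely,
\begin{align}\label{e:near}
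\cN(h,Qh)\le C/Q+CQ^3\big(\cN(h/2,1)-\cN(h,1)\big).
\end{align}
Indeed, the set $\{k\le1/(Q^2h)\}$ has $\fs$-measure at most $C/(Q^2h)$ by (c), and the integrand there is at most $Qh$. On the complement,
$$\operatorname{Re}\frac1{w+1/(Qh)}\le(1+Q)\operatorname{Re}\frac1{w+1},\qquad e^{-2kh}\le Q^2(e^{-kh}-e^{-2kh}).$$

Let $h_1=2^{-Q^6}h_0Q^{-2}$ and $j=\log_2(1/h_1)$. Suppose that $\cG(0,T)\le c_1\iota^2/j$ for all dyadic $T\in[h_1,1]$, where $c_1$ is a small universal constant. Summing over $T$ and using \eqref{e:cont}, we get
$$\cN(h,1)\le\cN(h,Qh)+c_1\iota^2+CQ^{-1/2}$$
for all dyadic $h\in[h_1,h_0Q^{-2}]$. For these $h$, it follows that $\cN(h,Qh)\ge c\iota^2$ and $\cN(h,1)\le CQ$. There are at least $Q^6$ of them. So for one of them the difference in \eqref{e:near} is at most $CQ^{-5}$. Then $c\iota^2\le C/Q$, which is false.

Hence $\cG(0,T)>c_1\iota^2/j$ for some $T$. Take $h=TH^{-5/2}$. By \eqref{e:cont},
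$$\int_0^\infty(e^{-l/2T}-e^{-l/T})\,\Gamma(h,l)\,dl\ge\frac{c_1\iota^2}{2j}.$$
Split this integral according to $l+h\in[D,2D]$, where $D=h,2h,4h,\dots$. The weight on such a piece is at most $C\min\{D/T,\,e^{-D/4T}\}$, and these bounds have bounded sum. By (b), the pieces with $D/T\notin[\eta^2,\eta^{-2}]$ contribute at most $C\eta^2$. This proves \eqref{e:two}.

Finally, let $\Phi(r,z)=\int_{D-h}^{2D-h}F_{h+l}(r+l,z)\,dl$. Then $\iint F_h\Phi\ge\eta$, while $\iint F_h\le C$ and $\iint\Phi\le CD$. So there is an admissible $(r,z)$ with $\Phi\ge c\eta$ and $F_h\ge c\eta/D$. Note that $D\le1+h$, since $\Gamma(h,l)=0$ for $l>1$. By \eqref{e:frost}, $\lambda\Phi$ is at most the integral of $A(q,t)\,dt/t$ over $[e^{r-h}(e^D-1),\,e^{r-h}(e^{2D}-1)]$. Three intervals of the form $[S,2S]$ cover this range. Also $A(q,s)\ge(1-e^{-h})\lambda F_h$ for $s=e^r(1-e^{-h})$. This gives \eqref{e:pair}.
\end{proof}

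\subsection{Many levels at one center}

\begin{theorem}\label{t:levels}
Suppose that $\bA\ge N^{0.9}$, and put $\lambda_k=H^{-3k-3}\bA$. After rescaling $X$, there are a point $p\ne o$, a reference measure at $p$, and scales $T_k,S_k$ for $1\le k\le\sqrt L$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $T_1\le1/H$ and $H^2T_{k+1}\le S_k\le T_k/100$.
\item $(\lambda_k,T_k)$ is a level at $p$.
\item $\int_{S_k/2}^{2S_k}A(p,t)\,dt/t\ge R^{-C}\lambda_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
All the $\lambda_k$ exceed $N^{-0.1}\bA$. Hence $A\le N^2\lambda_k$ by \eqref{e:crude}.

\emph{Step 1: the reference measure.} Choose a center and a scale that realize half of $\bA$, and rescale so that the scale is $1$. We apply Lemma \ref{l:two} with $\lambda=\bA$ and a fixed smooth $\chi$ equal to $1$ on $[0,\log2]$. Conditions (a) and (b) follow from \eqref{e:frost} and the definition of $\bA$.

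For (c), note that $\sqrt s|\nabla\varphi_s|+s|\partial_s\varphi_s|\le CN\varphi_{(1+1/N)s}$. Thus, with $s=e^r(1-e^{-h})$,
$$|\partial_rF_h|\le CN(1+|z|)h^{-1/2}F',\qquad F'=\lambda^{-1}\varphi_{(1+1/N)s}*\hat\mu(e^{(r-h)/2}z).$$
By \eqref{e:crude}, $F'\le CN/h$. Since $(1+|z|)^2\varphi_1\le CN\varphi_{1+1/N}$, also $\int(1+|z|)^2F'd\gamma\le CN^2$. Hence $h^2\iint|\partial_rF_h|^2\le N^C$. Estimate \eqref{e:spec} used only (b). Splitting the spectrum at $|\tau|=1/h$, we get $\iint F_h^2\le C/h+N^C$. So (c) holds with $h_0=N^{-C}$, and $\eta\ge c/L$.

Rescale again so that $S=1$. We obtain a point $q_0$, which we may perturb to be different from $o$, and $s_0\le H^{-2}$, with
$$\int_1^2A(q_0,t)\frac{dt}t\ge L^{-2}\bA,\qquad A(q_0,s_0)\ge H^{-3}\bA .$$
The function $\Psi_0=\Psi_{L^2\mu/\bA,\,1}$ of Lemma \ref{l:stable} vanishes at $q_0$. The measure $\mu/(20\bA)$ is a reference measure at every point of $\{\Psi_0\le20\}$.

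\emph{Step 2: leaving the apex.} Let $r_0=\sqrt{Ns_0}/10$, and let $\mu'$ be the restriction of $\mu$ to the complement of $B_{r_0}(o)$. Comparison with $A(o,s_0/100)$ shows that this ball contributes at most $100(e/100)^{N/2}N\bA$ to $A(q_0,s_0)$. Let $s_1=s_0/H^2$. In the chart at $q_0$, the function
$$z\mapsto s_1\,\varphi_{s_1}*\hat\mu'(\sqrt{s_0-s_1}\,z)$$
has $\gamma$-mean at least $\frac12H^{-5}\bA$, and it is at most $N\bA$. So it exceeds $\lambda_1$ on a set of measure at least $N^{-2}$. By stability, there is a point $q_1$ with $\Psi_0(q_1)\le1$ and $s_1\rho_{s_1}\mu'(q_1)\ge\lambda_1$. At distances beyond $2\sqrt{Ns_1}$ we have $\rho_{s_1}\le2^{N/2}e^{-N}\rho_{2s_1}$. Hence $q_1$ lies within this distance of the support of $\mu'$, and $d(q_1,o)\ge r_0/2$.

Put $\tau_1=s_0/H$. Let $\Phi_1$ be the maximum of $d(q_1,\cdot)/(10\sqrt{N\tau_1})$ and the zoom of $\Psi_0$ at $(q_1,\tau_1)$.

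\emph{Step 3: induction.} Suppose that $\Phi_k$ is $\tau_k$-stable, and that
$$\Phi_k(q_k)=0,\qquad A(q_k,s_k)\ge\lambda_k,\qquad s_k\le\tau_k/H .$$
Suppose also that $\{\Phi_k\le20\}$ is compact and avoids $o$, and that \eqref{e:ref} and the conclusions for all indices below $k$ hold at each of its points. We have arranged this for $k=1$.

In the manner of Ekeland's principle, let $(p_k,T_k)$ minimize
$$\Phi_k(q)+100(s/\tau_k)^{1/4}\qquad\text{subject to }A(q,s)\ge\lambda_k .$$
A minimizer exists, because $A(q,s)\to0$ as $s\to0$ uniformly on $\{\Phi_k\le20\}$. We have $T_k\le s_k$ and $\Phi_k(p_k)\le1$. Let $\Psi_k$ be the zoom of $\Phi_k$ at $(p_k,T_k)$. Since $10+100\cdot2^{-1/4}<100$, minimality gives
\begin{align}\label{e:light}
A(q,s)<\lambda_k\qquad\text{if }\Psi_k(q)\le10\text{ and }s\le T_k/2 .
\end{align}
Thus $(\lambda_k,T_k)$ is a level at every point of $\{\Psi_k\le2\}$.

We now work at $p_k$. By \eqref{e:frost}, \eqref{e:light} and stability, $\|U_{1/2}m_t\|_{L^2(\gamma)}\le3\lambda_k$ for $t\le T_k$. Apply Lemma \ref{l:mono} with $\Theta=1$, followed by Lemmas \ref{l:radial} and \ref{l:vol} and \eqref{e:moment}. We get
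$$A(p_k,T_k)-A(p_k,t)\le CR\lambda_k\log(T_k/t)+CR^2\sqrt N .$$
So $A(p_k,e^r)\ge\lambda_k/2$ on an interval $[\log T_k-c/R,\,\log T_k]$. Let $\chi$ be the indicator function of this interval, and let $\lambda=\lambda_k$.

Let $h\le\frac14$. If $\Psi_k(q(r,z))\le1$, then $F_{h+l}(r+l,z)\le C/(h+l)$. In all cases the same bound holds with an additional factor $N^2$. The measure $F_h(r,\cdot)\gamma$ is tame, so it gives mass at most $N^{-100}$ to $\{\Psi_k(q(r,\cdot))>1\}$. Hence $\Gamma(h,l)\le C/(h+l)$. Lemma \ref{l:two} therefore applies with $\iota=c/R$ and $h_0=\frac14$, and we may exclude the set $\{\Psi_k(q(r,z))>1\}$. It gives $q_{k+1}$, $s_{k+1}$ and $S_k$ with $\Psi_k(q_{k+1})\le1$, $H^2s_{k+1}\le S_k\le T_k/100$ and
$$\int_{S_k}^{2S_k}A(q_{k+1},t)\frac{dt}t\ge R^{-C}\lambda_k,\qquad A(q_{k+1},s_{k+1})\ge\lambda_{k+1}.$$
Put $\tau_{k+1}=S_k/H$ and $\omega_k=R^CS_k\mu/\lambda_k$. Let $\Phi_{k+1}$ be the maximum of $\Psi_{\omega_k,S_k}$ and the zoom of $\Psi_k$ at $(q_{k+1},\tau_{k+1})$. On $\{\Phi_{k+1}\le20\}$ we have $\Psi_k\le2$ and $\Phi_k\le2$, and (iii) holds for the index $k$. The constants do not depend on $k$. This completes the induction. Take $p$ to be the last point $q_{k+1}$.
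\end{proof}

\section{Integration across Scales}\label{s:neck}

\subsection{Basic setup and estimates}

Assume that there are a reference measure and a level $(\lambda,T)$ at $p$. Let $0<t_-<t_+\le T/50$. Let $(\pi_a)_{a>0}$ be a non-increasing family of measures on $\dR^N$, Lipschitz in $\log a$, and put $\dot\pi_a=-a\partial_a\pi_a$. For $a\in[t_-/2,t_+]$ we assume that $\pi_a$ and $\dot\pi_a$ are tame and concentrated on $\{J_{2a}>0\}$, and that
\begin{align}\label{e:pi}
\int e^{2\hE/P}d\pi_a\le P^C .
\end{align}

Let $\theta=1-4\sigma$. For $b\in[\sigma,2\sigma]$, write $a=(1-b)t$ and $q=\exp_p(\sqrt a\,\zeta/\theta)$. Define
$$K=\frac{(2\pi bt)^{-N/2}e^{-E_\theta(q,x)/bt}}{\rho_t(p,x)},\qquad u_b=\int K\,d\pi_a(\zeta),\qquad u=\fint_\sigma^{2\sigma}u_b\,db .$$
This is a kernel with $\alpha=4\sigma/b-1\in[1,3]$, $\kappa=\theta/b$ and $\beta^2=(1-b)/b$. By \eqref{e:Eup},
\begin{align}\label{e:ulow}
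u_b(x,t)\ge U_b\pi_a(\xi).
\end{align}

\begin{lemma}\label{l:Lambda}
For fixed $b$, we have $\Lambda\le P^C(1+u_b)\,\sn^j$ with $j=1$. If $\pi_a\le e^{CP}J_{2a}\gamma$, then the same holds with $j=0$.
\end{lemma}

\begin{proof}
We have $|Z|\le P^C(|\xi|+|\zeta|)$. By the triangle inequality,
$$K\le b^{-N/2}\exp\Big(\frac{|\xi|^2}2-\frac{(|\xi|-\sqrt{1-b}\,|\zeta|)^2}{2b}\Big).$$
Thus $K|\zeta|\le1$ when $|\zeta|\ge4(|\xi|+\sqrt N)$. Since $N-|Z|^2+\langle Z,\be\rangle^2\le N$, the first claim follows.

For the second, note that $J_{2a}\le J_{a/\theta^2}$, and that $J_{a/\theta^2}\gamma$ corresponds to $\rho_{a/\theta^2}(p,q)\,d\vol(q)$. In the exponent of $K\rho_{a/\theta^2}(p,q)$, the coefficient of $f(q)$ is $\theta(4\sigma-b)/(ab)>0$. So we may use $f(q)\le\frac12|\log_xq-\log_xp|^2$. Completing the square gives
$$K\rho_{a/\theta^2}(p,q)\le\Big(\frac{\theta^2}{ab}\Big)^{N/2}\varphi_1(Z),\qquad Z=\frac{\theta\log_xq-(4\sigma-b)\nabla f}{\sqrt{ab}} .$$
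By Bishop's comparison at $x$,
\begin{align}\label{e:dom}
\text{the image of }KJ_{2a}\gamma\text{ under }\zeta\mapsto Z\text{ is at most }\gamma .
\end{align}
Hence \eqref{e:expmom} holds with $\Sigma=e^{CP}$.
\end{proof}

Let $\Theta(u)=2-u$ for $u\le1$, and $\Theta(u)=1/u$ for $u\ge1$. Put
$$W(t)=t\int\rho\,\Theta(u)\,d\mu\le2A(p,t).$$
Let $\chi_b$ be either $(1-u)_+$ or $(1-u_b)_+$. In both cases $(1-u)_+\le\fint\chi_b\,db$.

\begin{lemma}\label{l:neck}
With $j$ as in Lemma \ref{l:Lambda}, we have
$$\max_{[t_-,t_+]}W\le W(t_-)+P^C(\mathrm I+\mathrm{II}+\mathrm{III}),$$
where
\begin{align*}
\mathrm I&=\int_{t_-/2}^{t_+}\frac{da}a\int I_\theta(a,\zeta)\,d\dot\pi_a(\zeta),\qquad
\mathrm{II}=\int_{t_-}^{t_+}dt\fint db\int\rho\,\chi_b\,\cE_a\,d\mu,\\
\mathrm{III}&=\int_{t_-}^{t_+}\frac{dt}t\fint db\int\sn^{1+j}\cE_a^2\,\rho\,d\fb\ \le\ P^CN^{(1+j)/2}\,V(p,t_-)^{1/2}.
\end{align*}
\end{lemma}

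\begin{proof}
We apply Lemma \ref{l:mono}. Under $\sD$, both $x$ and $q$ move with velocity $\nabla f$. Toponogov's inequality at $x$ and at $q$ gives
$$\sD f_q(x)\le\big(f(x)+f_q(x)-f(q)\big)+\big(f(q)+f_q(x)-f(x)\big)=2f_q(x).$$
Also $\sD$ annihilates $f(x)/t$ and $f(q)/t$. Hence $\sD K\ge0$. Since $-1\le\Theta'\le0$,
$$\sD\Theta(u)\le2\fint\int K\,d\dot\pi_a\,db .$$
Substitute $a=(1-b)t$ and $s=bt$. Then $da\,ds=t\,dt\,db$ and $s\in[\sigma a,4\sigma a]$. Since $\cE_a\ge1$, the first term in Lemma \ref{l:mono} contributes at most $\sigma^{-1}\mathrm I$.

For the second term, let $\psi=-\Theta'(u)=\min\{1,u^{-2}\}$. Then
$$-t\nabla(\rho\Theta)=\rho\psi\big([\alpha]\nabla f+t\nabla u\big)+\rho\big(\Theta-\psi[\alpha]\big)\nabla f .$$
Since $\alpha\ge1$, we have $\Theta-\psi[\alpha]\le\Theta-\psi u=2(1-u)_+$. Moreover, $\sqrt t|\nabla u|\le P^C\Lambda$ and $|\nabla\psi|\le C(1+u)^{-3}|\nabla u|$. So Lemma \ref{l:kernel} applies to the first summand with $F=P^C\sn^{1+j}$. Lemma \ref{l:radial} applies to each $\chi_b$ with $F=P^C\sn^j$. This gives $\mathrm{II}$ and $\mathrm{III}$. The bound on $\mathrm{III}$ follows from Lemma \ref{l:vol}, \eqref{e:EhE}, \eqref{e:moment} and H\"older's inequality.
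\end{proof}

\begin{corollary}\label{c:growth}
In the setting of Theorem \ref{t:levels}, let $t_-=T_{k+1}/2$ and $t_+=2S_k$. Let $P\le L^c$, with $c$ small. Then
$$\mathrm I+\mathrm{II}+\mathrm{III}\ge P^{-C}\lambda_k .$$
\end{corollary}

\begin{proof}
The same substitution, Lemma \ref{l:focus} and \eqref{e:pi} give
$$\int_{S_k/2}^{2S_k}dt\int\rho\,(1+u)\,d\mu\le P^C\lambda_k .$$
Since $\Theta\ge1/(1+u)$, the Cauchy--Schwarz inequality and Theorem \ref{t:levels}(iii) give $\max W\ge P^{-C}\lambda_k$. On the other hand, $W(t_-)\le2\lambda_{k+1}=2H^{-3}\lambda_k$, which is much smaller.
\end{proof}

Let $\ell=L^{c_0}$, where $c_0>0$ is a small universal constant. In the next two subsections we prove that
\begin{align}\label{e:main}
\bA\le Ne^{-\ell/3}.
\end{align}
Suppose not, and take $p,\lambda_k,T_k,S_k$ from Theorem \ref{t:levels}.

\subsection{Lower bound of the volume}\label{ss:low}

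Take $P=R$ and $\bar U=\fint_\sigma^{2\sigma}U_b\,db$. We pass from large scales to small ones, and we record the curvature only in directions that are not yet covered. For $t\in[T_{k+1}/2,\,2S_k]$ set
$$\nu_t=\lambda_k^{-1}\,m_t\big|_{\{\bar U\pi_t\le1\}},\qquad\text{where }\pi_a=\int_{4a}^\infty\nu_t\,\frac{dt}t .$$
Set $\nu_t=0$ for all other $t$. Since $\pi_t$ involves only scales above $4t$, this defines $\nu_t$ by downward induction. Let $\pi=\int_0^\infty\nu_t\,dt/t$.

Each $\nu_t$ is tame. By \eqref{e:frost} and stability, for $t$ in the $k$-th range,
$$\int\bar U\nu_t\,d\nu_t\le\sigma^{-1}|\nu_t|+N^{-90}t/T_k .$$
In $\int\bar U\pi\,d\pi$, pairs of scales with ratio at least $4$ contribute at most $2|\pi|$, by the definition of $\nu_t$. For the other pairs we use the last estimate and the positive definiteness of $\bar U$. Therefore
$$|\pi|^2\le\|U_{1/2}\pi\|_{L^2(\gamma)}^2\le\int\bar U\pi\,d\pi\le C\sigma^{-1}|\pi|+1 .$$
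Thus $|\pi|\le\|U_{1/2}\pi\|_{L^2(\gamma)}\le CR^3$. With \eqref{e:moment}, this verifies the assumptions on $\pi_a$. Moreover, the numbers
$$\delta_k=\int_{T_{k+1}/2}^{2S_k}|\nu_t|\frac{dt}t$$
have sum at most $CR^3$.

Consider the $k$-th range, with $\chi_b=(1-u)_+$ and $j=1$. We have $\dot\pi_a=\nu_{4a}$, and only scales from the $k$-th range enter $\mathrm I$. By \eqref{e:ulow}, $u\ge\bar U\pi_t(\xi)$, so $\chi_bm_t\le\lambda_k\nu_t$. Lemma \ref{l:focus}, \eqref{e:EhE}, \eqref{e:moment} for $\pi$, and the Cauchy--Schwarz inequality now give
$$\mathrm I+\mathrm{II}\le\big(R^C\delta_k^{1/2}+N^{-20}\big)\lambda_k .$$
Since $\sum\delta_k\le CR^3$, there is $k_1\le R^C$ for which this is less than half of the lower bound in Corollary \ref{c:growth}. For this index,
$$\lambda_{k_1}\le R^CN\,V(p,T_{k_1+1}/2)^{1/2}.$$
But $\lambda_{k_1}\ge e^{-R^C}Ne^{-\ell/3}$, and $R^C=o(\ell)$. Hence
\begin{align}\label{e:noncollapse}
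V(p,t)\ge e^{-\ell}\qquad\text{for }t\le T_{k_1+2}.
\end{align}

\subsection{The non-collapsed scales}\label{ss:non}

Now take $P=\ell$. Let $\delta=\ell^{-C_1}$, where $C_1$ is a large universal constant. By \eqref{e:noncollapse} and the monotonicity of $V$, there is $k\le k_1+C\ell/\delta$ with
$$V_0:=V(p,T_{k-1})\ge e^{-\ell},\qquad V(p,T_{k+2})\le(1+\delta)V_0 .$$
We choose $c_0$ after $C_1$, so that $k+2\le\sqrt L$. Define
$$\tilde J_a=\fint_2^4J_{sa}\,ds,\qquad\pi_a=\frac3{V_0}\tilde J_a\gamma,\qquad\nu_a=\frac3{V_0}(J_a-\tilde J_a)\gamma .$$
For $a\in[t_-/2,t_+]$, the measures $\pi_a$, $\dot\pi_a$ and $\nu_a$ are at most $\bar\pi=CV_0^{-1}J_{T_{k+2}}\gamma$. This measure is tame and has mass at most $C$. Since $\int e^{\hE/20}d\bar\pi\le e^{CP}$, H\"older's inequality gives $\int e^{2\hE/P}d\bar\pi\le C$. So the assumptions on $\pi_a$ hold, and Lemma \ref{l:Lambda} allows $j=0$. Telescoping gives
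\begin{align}\label{e:tele}
\int_{t_-/2}^{t_+}(\dot\pi_a+\nu_a)\frac{da}a\le\frac C{V_0}\big(J_{T_{k+2}}-J_{T_{k-1}}\big)\gamma,
\end{align}
and the right side has mass at most $C\delta$.

Take $\chi_b=(1-u_b)_+$. To estimate it, let $y=\exp_p(\sqrt a\zeta)$ and $x_b=\exp_p((1-b)\sqrt t\,\xi)$. The Hessian comparison along $[pq]$ and along $[px]$ gives, respectively,
$$E_\theta(q,x)\le\tfrac12d(x,y)^2,\qquad\rho_a(p,y)\,\rho_{bt}(y,x)\ge\rho_t(p,x)\,\rho_{ab}(x_b,y).$$
Therefore
\begin{align}\label{e:ub}
u_b(x,t)\ge\frac3{V_0}V(x_b,ab)-\frac1{\rho_t(p,x)}\int\rho_{bt}(y,x)\,d\nu_a(\zeta).
\end{align}
The function $\Psi_{\vol/V_0,\,T_{k-1}/2}$ of Lemma \ref{l:stable} vanishes at $p$. If it is at most $1$ at $x_b$, then $V(x_b,ab)\ge V_0/e$, by the monotonicity of $V$. So the first term in \eqref{e:ub} is at least $1$, outside a set of $m_t$-measure at most $N^{-100}\lambda_kt/T_k$. By \eqref{e:moment}, these sets contribute at most $N^{-20}\lambda_k$ to $\mathrm{II}$. Elsewhere, $\chi_b$ is at most the subtracted term in \eqref{e:ub}. Substituting $(a,s)$ for $(t,b)$ as before, we get
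$$\mathrm{II}\le\sigma^{-1}\int_{t_-/2}^{t_+}\frac{da}a\int I_1(a,\zeta)\,d\nu_a(\zeta)+N^{-20}\lambda_k .$$
Lemma \ref{l:focus}, \eqref{e:tele} and the Cauchy--Schwarz inequality now give
\begin{align}\label{e:small}
\mathrm I+\mathrm{II}\le\big(P^C\delta^{1/2}+N^{-10}\big)\lambda_k .
\end{align}
If $C_1$ is large, Corollary \ref{c:growth} yields $\lambda_k\le P^C\,\mathrm{III}\le P^C\sqrt N$. This contradicts $\lambda_k\ge N^{0.8}$, and proves \eqref{e:main}.

\subsection{The case of almost maximal volume}

Let $\delta=1-v$. We show that, for a large universal constant $C_2$,
\begin{align}\label{e:almost}
\sup A\le R^C\sqrt N\,\delta\qquad\text{if }\delta\le R^{-C_2}.
\end{align}

Let $\lambda=\sup A$ and $P=R$. Fix $p\ne o$ and a scale $t_+$, and rescale so that $t_+\le10^{-4}$. Then $\vol/30$ is a reference measure at $p$, and $(\lambda,1/100)$ is a level with $\Psi=0$. Repeat Subsection \ref{ss:non} with $2$ in place of $3/V_0$, and let $t_-\to0$. Since $V\ge\frac12$ everywhere, the first term in \eqref{e:ub} is always at least $1$. The right side of \eqref{e:tele} becomes $C(1-J_\infty)\gamma$, where $J_\infty=\lim J_t$, and it has mass $C\delta$. So \eqref{e:small} holds with $\lambda$ in place of $\lambda_k$. By \eqref{e:dom}, $u\le2$, and so $W\ge A/2$. Also $W(t_-)\to0$. Lemma \ref{l:neck} gives
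\begin{align}\label{e:absorb}
A(p,t_+)\le\tfrac12\lambda+R^C\,\mathrm{III}.
\end{align}

It remains to show that $\mathrm{III}\le C\sqrt N\delta$. Write $\cE_a^2\le16+(\cE_a^2-16)_+$. For fixed $x$, the variable $|\xi|^2$ has the $\chi^2_N$ distribution with respect to the normalized measure $\rho_t(p,x)\,dt/t$. By Lemma \ref{l:vol},
$$\int_0^\infty\frac{dt}t\int\sn\rho\,d\fb\le C\sqrt N\int_0^\infty\frac{dt}t\int\rho\,d\fb\le C\sqrt N\delta .$$
For the other term, let $\gamma_\pm$ be the centered Gaussian measures with variances $1\pm N^{-1/2}$. Then $\sn\gamma\le C\sqrt N(\gamma_++\gamma_-)$. The function $e^{-\hE_\tau}$ is at most $1/24$, and its $\gamma_\pm$-mean is at least $v/24$. Hence $\gamma_\pm\{\hE_\tau>4\}\le2\delta$. Lemma \ref{l:gauss}(i) and Gaussian isoperimetry give
$$\gamma_\pm\big\{\hE_\tau^{1/2}>2+s\big\}\le2\delta e^{-cs^2},\qquad s\ge0 .$$
Thus $\int\sn(\hE_\tau^2-16)_+d\gamma\le C\sqrt N\delta$. Lemma \ref{l:vol} now gives the bound on $\mathrm{III}$. Taking the supremum in \eqref{e:absorb} proves \eqref{e:almost}.

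\begin{proof}[Proof of Theorem B]
If $1-v\le R^{-C_2}$, use \eqref{e:almost}. Otherwise \eqref{e:main} gives $\bA\le R^{C_2}Ne^{-\ell/3}(1-v)$. In both cases the theorem follows with $c=c_0/2$.
\end{proof}

\section{The Sharp Inequality}

\begin{proof}[Proof of Theorem A]
Let $X$ be the cone over $M$. Then $N=n+1$ and $v=\vol(M)/\vol(\dS^n)$. At distance $r$ from the apex, $\scal_X=r^{-2}(\scal_M-n(n-1))$. Integration in polar coordinates gives, for every $t$,
$$A(o,t)=\frac1{2(n-1)\vol(\dS^n)}\int_M\big(\scal_M-n(n-1)\big).$$
So Theorem B gives \eqref{e:A}, after decreasing $c$ and increasing $n_0$. With $\epsilon=e^{-(\log n)^c}<1$, this reads
\begin{align}\label{e:final}
\int_M\scal\le n(n-1)\big(\epsilon\vol(\dS^n)+(1-\epsilon)\vol(M)\big).
\end{align}
By Bishop's theorem, $\vol(M)\le\vol(\dS^n)$, with equality only for the unit sphere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Alex}]
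Let $M_i\to Y$ without collapse. After rescaling, we may assume that $\sec_{M_i}\ge1$. The volumes converge. By \cite{LP24}, the measures $\scal_{M_i}\cdot\vol$ converge weakly to a measure on $Y$ that equals $\scal\cdot\vol$ on the smooth part $Y_1$. This limit is nonnegative. So \eqref{e:final} holds with $\int_{Y_1}\scal$ on the left and $\vol(Y)$ on the right. Equality in the conjectured bound forces $\vol(Y)=\vol(\dS^n)$, and then $Y=\dS^n$.

Now let $M$ be smooth and compact, with $\sec\ge1$ and nonempty convex boundary. By \cite[Theorem A and Corollary B]{RW23}, for every $\kappa<1$ the double of $M$ has a smooth metric with $\sec>\kappa$. This metric can be chosen to agree with the given one outside an arbitrarily small neighborhood of $\partial M$. Rescale it and apply \eqref{e:A}. The integrand on the left is nonnegative, and the right side decreases with the volume. We may therefore discard the modified region and let $\kappa\to1$. This gives
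$$2\int_M\scal\le n(n-1)\big(\epsilon\vol(\dS^n)+2(1-\epsilon)\vol(M)\big)\le n(n-1)\vol(\dS^n).$$
If equality holds, the double is an Alexandrov space with curvature $\ge1$ and maximal volume. Then it is $\dS^n$, and $M$ is a hemisphere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM12} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem{GLL26} J.~Ge, C.~Li and R.~Li, \emph{Total scalar curvature under a curvature operator lower bound}, arXiv:2609.19851.

\bibitem{GW79} R.~E.~Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem{JN21} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).

\bibitem{JL26} Y.~Jiang and N.~Li, \emph{Curvature integral, volume ratio, bi-Lipschitz for spaces with curvature bounded below}, arXiv:2609.29982.

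\bibitem{LP24} N.~Lebedeva and A.~Petrunin, \emph{Curvature tensor of smoothable Alexandrov spaces}, Geom. Topol. 28 (2024).

\bibitem{Led01} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem{Li26} N.~Li, \emph{Bounding curvature measure on manifolds with singularities}, arXiv:2606.08887.

\bibitem{LN20} N.~Li and A.~Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. 3 (2020).

\bibitem{Pet07} A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry XI, Int. Press, 2007.

\bibitem{Pet09} A.~Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).

\bibitem{RW23} P.~Reiser and D.~J.~Wraith, \emph{A generalization of the Perelman gluing theorem and applications}, arXiv:2308.06996.

\bibitem{Xu26a} G.~Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.

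\bibitem{Xu26b} G.~Xu, \emph{Integral of scalar curvature: sharp asymptotic bounds and rigidity}, arXiv:2609.26357.

\end{thebibliography}

\end{document}
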